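\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,fullpage,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{conj}{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\SD}{\operatorname{SD}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\p}{\mathcal P}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\G}{\mathcal G}
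\newcommand{\HH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Db}{\overline{\Delta}}

\begin{document}
\title[Strange duality on del Pezzo surfaces]{Strange duality on del Pezzo surfaces and the spanning problem for determinantal semi-invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Le Potier's strange duality conjecture predicts that the sections of two determinant line bundles, on two different moduli spaces of sheaves on a del Pezzo surface, form dual vector spaces. Equivalently, both spaces should be spanned by theta functions, which are the geometric counterparts of Schofield's determinantal semi-invariants.

We study this conjecture on all del Pezzo surfaces of Picard rank at least two. We first prove it, for arbitrary ranks and first Chern classes, under an explicit inequality which holds as soon as both discriminants exceed $3/2$. When one class has rank zero and a big, $2$-connected determinant, it is enough that the other discriminant exceeds $1$.

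We then show that the conjecture is false without such a hypothesis. It fails on $\PP^1\times\PP^1$, and the constant in our inequality is optimal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $X$ be $\PP^1\times\PP^1$ or the blow-up of $\PP^2$ in $k$ points in general position, $1\le k\le 8$. We work over $\CC$ and put $H=-K_X$. For $u\in K(X)$, let $\M(u)$ be the stack of $H$-Gieseker semistable sheaves of class $u$. We only consider classes of sheaves of dimension one or two.

We call $(v,w)$ an \emph{orthogonal pair} if $H\cdot c_1(v\cdot w)>0$ and there are $E\in\M(v)$ and $F\in\M(w)$ with $H^*(E\otimes F)=0$. For such a pair, $R\Gamma(E\otimes F)$ is a complex of rank zero and amplitude $[0,1]$ on $\M(v)\times\M(w)$. Its determinant $\theta$ is a non-zero section of a line bundle $\Theta_w\boxtimes\Theta_v$, and it defines a linear map
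$$
\SD_{v,w}:H^0(\M(v),\Theta_w)^*\longrightarrow H^0(\M(w),\Theta_v).
$$
When these line bundles descend to the moduli spaces, the spaces of sections are the usual ones. The following conjecture goes back to Le Potier. For del Pezzo surfaces it is stated in \cite[Conjecture 1.1]{BGJ16}.

\begin{conj}[\textbf{Strange duality}] For every orthogonal pair $(v,w)$, the map $\SD_{v,w}$ is an isomorphism.
\end{conj}

The image of $\SD_{v,w}$ is spanned by the sections $\theta(E,-)$, and its transpose is $\SD_{w,v}$. So the conjecture asks \emph{whether theta functions span $H^0(\M(w),\Theta_v)$} for every orthogonal pair.

\subsection{The spanning problem and the main results}
The surface $X$ is derived equivalent to an acyclic bound quiver algebra, and theta functions correspond to Schofield's semi-invariants. Our starting point is the treatment of these semi-invariants by Chindris and Kline \cite[Section 2.3]{CK20}. To decide if a weight belongs to the orbit semigroup of a module, they begin with a spanning set of determinants attached to arbitrary modules. They then show that, modulo the annihilator of the given module, only partners of projective dimension at most one contribute. Those form a single irreducible family, so its general members suffice.

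Our proof has two analogous steps. We produce a spanning set of determinants attached to possibly unstable complexes, and we show that the unstable ones contribute nothing new.

Write $r(u)$ for the rank of $u$, and $\Delta(u)=c_1^2/2r^2-\ch_2/r$ if $r(u)>0$. We call $u$ \emph{admissible} if $\chi(u,u)<0$ and, in case $r(u)=0$, the class $c_1(u)$ is $2$-connected. The last condition means that $L_1\cdot L_2\ge2$ whenever $c_1(u)=L_1+L_2$ with $L_1,L_2$ effective and non-zero. For admissible $u$, put
$$
\epsilon(u):=\frac{r(u)^2}{-\chi(u,u)}=
\begin{cases}1/(2\Delta(u)-1)&\text{if }r(u)>0,\\ 0&\text{if }r(u)=0.\end{cases}
$$

\begin{theorem}[\textbf{Strange duality on del Pezzo surfaces}]\label{main-thm}
Let $(v,w)$ be an orthogonal pair of admissible classes on $X$ such that
\begin{equation}\label{hyp}
\epsilon(v)+\epsilon(w)<1.
\end{equation}
Then $\SD_{v,w}$ is an isomorphism.

Consequently, $F\in\M(w)$ lies outside the base locus of $\Theta_v$ if and only if $H^*(E\otimes F)=0$ for a general $E\in\M(v)$.
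\end{theorem}

For positive ranks, \eqref{hyp} holds whenever both discriminants exceed $3/2$. If $r(w)=0$, it says that $\Delta(v)>1$.

Strange duality is a theorem for curves \cite{Bel08,MO07}, and its analogue for quivers without relations is due to Derksen and Weyman \cite{DW00}. On rational surfaces, the cases that we know of are special. Pairs in which one class has rank zero are treated in \cite{Dan02,Abe10,GY15,Yua17,Yua18}, with strong restrictions on the rank, the Chern classes or the linear system. Yuan's paper \cite{Yua18} already uses quiver semi-invariants, on $\PP^2$. When one moduli space is a Hilbert scheme of points, rank bounds and injectivity results are obtained in \cite{BGJ16,GL19,Joh19}. Theorem \ref{main-thm} allows both ranks to be arbitrary, and its bound is independent of the ranks and of the surface.

Our second result shows that a hypothesis like \eqref{hyp} is necessary.

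\begin{theorem}\label{counter-thm} Let $X=\PP^1\times\PP^1$.
\begin{enumerate}[(i)]
\item There is an orthogonal pair, of ranks one and two, for which $\SD_{v,w}$ has rank $1$ and its target has dimension $10$. In particular, the conjecture is false.
\item For every $r\ge2$ there is an orthogonal pair of admissible classes with $\epsilon(v)+\epsilon(w)=r^2/(r^2-2)$ for which $\SD_{v,w}$ is not surjective. Thus the constant $1$ in \eqref{hyp} cannot be increased.
\end{enumerate}
\end{theorem}

The proof of Theorem \ref{main-thm} uses the space of quotients of class $w$ of an object of class $v^\vee+w$. Such spaces appear in \cite{Bel08,MO07,DSW07,BGJ16}, where their points are counted and compared with a dimension formula. We need neither finiteness nor a dimension formula. Instead, Serre duality on the derived Quot space expresses every section in terms of the theta functions of the kernels. Unstable kernels are then removed with Halpern-Leistner's quantization theorem. The input for this step is the following statement, which may be of independent use.

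\begin{prop}\label{main-prop}
Under the hypotheses of Theorem \ref{main-thm}, put $S=v^\vee$ and $Q=w$. There exist a divisorial Bridgeland stability condition, with slicing $\p$, and rational directions $\phi_S\in(-1,0)$, $\phi_Q\in(0,1)$ with $\phi_Q-\phi_S<1$, such that the following hold.
\begin{enumerate}[(i)]
\item The objects of class $Q$ in $\p(\phi_Q)$ form a non-empty, smooth, irreducible stack $\cQ$. Outside a closed subset of codimension at least two, they are Gieseker semistable sheaves. The same holds for the stack $\cS$ of objects of class $S$ in $\p(\phi_S)$, with sheaves replaced by their derived duals.
\item Let $W,U\in\p([\phi_S,\phi_Q])$ and $0\ne G\in\p((\phi_Q-1,\phi_S))$ satisfy $[W]+[G]=S$ and $[U]=Q+[G]$. Then $\chi(W,U)<0$.
\end{enumerate}
\end{prop}

The terminology is explained in Section \ref{stab-sec}. In Picard rank at least two, the natural weights $\chi(S,-)$ and $\chi(-,Q)$ need not define a divisorial stability condition, even for large discriminants. We correct each of them by half of an anticanonical weight. A similar shift occurs in the theory of magic windows \cite{HLS20}.

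\section{Background on moduli of sheaves and complexes}

\subsection{Semistable sheaves}
Put $d(\alpha)=H\cdot c_1(\alpha)$, and let $\pt$ be the class of a point. By Riemann--Roch,
$$
\chi(\alpha,\beta)=-\langle\alpha,\beta\rangle+\tfrac12\omega(\alpha,\beta),\qquad
\omega(\alpha,\beta)=r(\alpha)d(\beta)-r(\beta)d(\alpha),
$$
where $\langle\cdot,\cdot\rangle$ is the symmetric form determined by
$$
\Db(\alpha):=\langle\alpha,\alpha\rangle+r(\alpha)^2=c_1(\alpha)^2-2r(\alpha)\ch_2(\alpha).
$$
For a real divisor $B$, write $\ch^B=e^{-B}\ch$.

We will use the following standard count. Consider filtered objects of class $u$ in the heart of a t-structure, with factors $F_1,\dots,F_l$, where $F_1$ is the subobject. If $\Ext^{\ge2}(F_j,F_i)=0$ for $i\le j$, they form a smooth stack of dimension
\begin{equation}\label{count}
\langle u,u\rangle+\sum_{i<j}\chi(F_i,F_j).
\end{equation}
The locus of the underlying objects has at most this dimension. In particular, $\M(u)$ is smooth of dimension $\langle u,u\rangle$.

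The proof of the next lemma is the diagonal argument of \cite{ES93,KLS06}, applied to pairs.

\begin{lemma}\label{irr-lemma} If $\M(u)$ is non-empty, then it is irreducible.
\end{lemma}

\begin{proof}
Fix $n\gg0$. Consider pairs $(F,s)$ with $F\in\M(u)$ and $s\in H^0(F(nH))$, where $s$ lies in no proper subsheaf with the same reduced Hilbert polynomial. They have a fine projective moduli space $P$ \cite{LP93}, which is smooth and surjects onto $\M(u)$. It is enough to show that $P$ is connected.

Fix $(F_0,s_0)\in P$. Evaluation at $s_0$ is injective on $\Hom(F_0,F)$, and $\Ext^2(F_0,F)=0$. So the cone of $\RHom(F_0,F)\to H^0(F(nH))$ is a vector bundle on $P$, of rank $\dim P$. Its section induced by $s$ vanishes exactly where some map $F_0\to F$ sends $s_0$ to $s$. This happens only at $(F_0,s_0)$. Hence the top Chern number is positive on the component containing $(F_0,s_0)$, and zero on every other component. But the Chern classes depend only on $[F_0]=u$, so there is only one component.
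\end{proof}

\begin{lemma}\label{codim-lemma}
\begin{enumerate}[(i)]
\item Let $r(u)>0$. In the stack of $\mu_H$-semistable torsion-free sheaves of class $u$, those which are not $\mu_H$-stable have codimension at least $1$ if $\Delta(u)>1-1/r(u)$, and at least $2$ if $\Delta(u)>1$.
\item Let $u$ be admissible of rank zero, and fix $B$. The pure sheaves of class $u$ which are not stable for the slope $\ch_2^B/d$ form a locus of dimension at most $\langle u,u\rangle-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Consider an extension, in either order, of $\mu_H$-semistable sheaves $F_1,F_2$ of the same slope and of ranks $r_1\le r_2$. Their discriminants $\Delta_i$ are non-negative by Bogomolov's inequality. The number $g=-\frac12(c_1(F_1)/r_1-c_1(F_2)/r_2)^2$ is non-negative by the Hodge index theorem. With $r=r_1+r_2$, we have
$$
r\Delta(u)=r_1\Delta_1+r_2\Delta_2+\tfrac{r_1r_2}{r}g\le r_2(\Delta_1+\Delta_2+g).
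$$
Therefore
$$
-\chi(F_1,F_2)=-\chi(F_2,F_1)=r_1r_2(\Delta_1+\Delta_2+g-1)\ge r_1(r\Delta(u)-r_2).
$$
The last number exceeds $0$ in the first case and $1$ in the second. Now use \eqref{count}.

(ii) Such a sheaf has a filtration with $l\ge2$ stable factors of non-increasing slopes, and \eqref{count} applies to it. With $L_i=c_1(F_i)$, we get
$$-\sum_{i<j}\chi(F_i,F_j)=\tfrac12\sum_iL_i\cdot(c_1(u)-L_i)\ge l.\qedhere$$
\end{proof}

\subsection{Stability conditions}\label{stab-sec}
For real divisors $B,A$ with $A$ ample, the \emph{divisorial} stability condition $\sigma_{B,A}$ has central charge
$$
Z_{B,A}=-\ch_2^B+\tfrac12A^2r+i\,A\cdot\ch_1^B.
$$
Its heart $\p((0,1])$ is the tilt of $\operatorname{Coh}X$ at the $\mu_A$-slope $A\cdot B$. It has the support property and depends continuously on $(B,A)$ \cite{Bri08,AB13,MS17}. We call $\Ima(e^{-i\pi\phi}Z_{B,A})$, up to a positive factor, the \emph{weight} of the phase $\phi$. We say that $\phi$ is a \emph{rational direction} if its weight can be scaled to be rational on $K(X)$.

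We use the following known facts.

\begin{theorem}\label{facts} Let $\sigma=\sigma_{B,A}$.
\begin{enumerate}[(1)]
\item \cite{Bri08,MS17} Each class has a locally finite wall and chamber decomposition, and the stability of a given object is open in $\sigma$. Stable objects of integer phase are shifts of skyscraper sheaves or of $\mu_A$-stable vector bundles.
\item \cite{Mar17} For $\phi\notin\ZZ$, derived duality identifies $\p_{B,A}(\phi)$ with $\p_{-B,A}(-\phi)$.
\item \cite{LQ14,MS17} Let $B$ be rational, $r(u)\ge0$, $H\cdot\ch_1^B(u)>0$ and $t\gg0$. The $\sigma_{B,tH}$-semistable objects of class $u$ in the heart are slope-semistable sheaves, and slope-stable sheaves of class $u$ are $\sigma_{B,tH}$-stable. Here the slope is $\mu_H$ in positive rank and $\ch_2^B/d$ in rank zero.
\item \cite{Tod08,PT19,BLM21,AHLH23} Semistability is open in families, and objects of bounded mass in a heart form a bounded family. Suppose that $\sigma$ has two rational directions $\phi,\phi'$ with $\phi-\phi'\notin\ZZ$. Then the objects of $\p((\phi-1,\phi])$ form an algebraic stack, locally of finite type and with affine diagonal. The relative Quot spaces of fixed class in this heart are proper. The semistable objects of a fixed class have a proper good moduli space.
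\end{enumerate}
\end{theorem}

Put $\delta_{B,\rho}=\ch_2^B-\frac12\rho^2r$ for $\rho>0$. A direct computation shows that the weight of $\phi\in(0,1)$ for $\sigma_{B,A}$ is $\delta_{B',\rho}$, where
\begin{equation}\label{weight-eq}
B'=B-\cot(\pi\phi)A,\qquad \rho^2=A^2/\sin^2(\pi\phi).
\end{equation}
Part (i) of the next lemma is a form of Bertram's nested wall lemma; see also \cite{Li25}. For $A$ proportional to $H$, part (ii) is essentially due to Li and Zhao \cite{LZ19}.

\begin{lemma}\label{twist-lemma} Let $\p$ be the slicing of a divisorial stability condition.
\begin{enumerate}[(i)]
\item For $\phi\in(0,1)$, the categories $\p(<\phi)$, $\p(\phi)$ and $\p(>\phi)$ depend only on the weight $\delta$ of $\phi$. We denote them by $\p(<\delta)$, $\p(\delta)$ and $\p(>\delta)$.
\item For $\phi\notin\ZZ$, we have $\p(\le\phi)\otimes K_X\subseteq\p(<\phi)$. Hence $\Ext^{\ge2}(Y,F)=0$ for $Y\in\p(\le\phi)$ and $F\in\p(\ge\phi)$.
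\item A stable object either satisfies $\Db\ge0$, or is a shift of a line bundle on a $(-1)$-curve.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{weight-eq}, the triples $(B,A,\phi)$ with weight $\delta$ form a connected set. A stable object of phase $\phi$ remains stable for nearby triples. Its phase remains $\phi$, because $\delta$ vanishes on it. Since extremal phases vary continuously, the filtration of any object with factors in $\p(>\phi)$, $\p(\phi)$, $\p(<\phi)$ is locally constant.

(ii) We may assume that $\phi\in(0,1)$, with weight $\delta_{B,\rho}$. Let $0<c<2\rho/\sqrt{H^2}$. By \eqref{weight-eq}, there is $t>0$ such that $\delta_{B-cH,\rho}$ and $\delta_{B,\rho}$ are the weights of two phases $\psi<1-\psi$ for $\sigma_{B-cH/2,\,tH}$. So $\p(\le\delta_{B-cH,\rho})\subseteq\p(<\delta_{B,\rho})$. Iterating gives
$$
\p(\le\delta_{B,\rho})\otimes K_X=\p(\le\delta_{B-H,\rho})\subseteq\p(<\delta_{B,\rho}).
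$$
The second assertion follows by Serre duality.

(iii) For integer phase, use Theorem \ref{facts}(1) and Bogomolov's inequality. Otherwise (ii) gives $\chi(F,F)\le1$. So $\Db(F)=r(F)^2-\chi(F,F)\ge0$ unless $F$ is exceptional of rank zero. Such objects are shifts of line bundles on $(-1)$-curves by \cite{KO95}.
\end{proof}

Write $\M_\delta(u)$ for the stack of objects of class $u$ in $\p(\delta)$. It is smooth of dimension $\langle u,u\rangle$ by (ii). Suppose that $\delta=\delta_{B,\rho}$ vanishes on $u$, and that $r(u)\ge0$ and $H\cdot\ch_1^B(u)>0$. For $\tau\ge0$,
\begin{equation}\label{ray}
\delta+\tau\,\omega(u,-)\ \text{ is the weight of the phase of $u$ for }\sigma_{B,tH},
\end{equation}
where $t^2H^2=\rho^2+2\tau H\cdot\ch_1^B(u)$. The heart of $\sigma_{B,tH}$ does not depend on $t$.

\subsection{Determinants and $\Theta$-strata}
Stacks of complexes carry their natural derived structure \cite{TV07}. We use determinants of perfect complexes as in \cite{STV15}, and Grothendieck duality as in \cite{GR17} and \cite[Section 6.4]{Lur18}.

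Complexes of rank zero and amplitude $[0,1]$ form a smooth higher stack, with charts given by spaces of square matrices. The determinant of a matrix descends to this stack. So every such complex $\G$, on any derived stack, has a canonical section $\theta_\G$ of $(\det\G)^{-1}$.

The next lemma is a derived version of the transformation law for residues.

\begin{lemma}\label{res-lemma}
Let $Z$ be a proper quasi-smooth derived algebraic space of virtual dimension zero, with dualizing line bundle $K_Z$ and trace $\Tr:H^0(Z,K_Z)\to\CC$. Let $\G$ be a complex of rank zero and amplitude $[0,1]$ on $Z$. Suppose that $\G$ has a section whose derived zero locus is a reduced point $z$. Then the functional $s\mapsto\Tr(s\,\theta_\G)$ on $H^0(Z,K_Z\otimes\det\G)$ is evaluation at $z$, followed by an isomorphism of the fibre with $\CC$.
\end{lemma}

\begin{proof}
The stack $\mathcal Y$ of such complexes together with a section has smooth charts
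$$Y_n=\{(M,g)\in\CC^{n\times n}\times\CC^n\mid Mg=0\}.$$
Let $\mathcal Y^0\subset\mathcal Y$ be the zero section, with charts $Y_n^0=\{g=0\}$. The scheme $Y_n$ is a complete intersection, $Y_n^0$ is a smooth component of it, and the annihilator of the ideal $(g_1,\dots,g_n)$ is generated by $\det M$. So the universal $\theta$ factors through a map $e:\OO_{\mathcal Y^0}\to\det^{-1}$. Moreover, $R\mathcal{H}om(\OO_{\mathcal Y^0},\det^{-1})$ is a line bundle on $\mathcal Y^0$ generated by $e$.

Let $f:Z\to\mathcal Y$ be the classifying map. Its base change to the smooth stack $\mathcal Y^0$ has source $z$. Hence $f$ is quasi-smooth near $z$, and so it has finite Tor-dimension there. It follows that $f^*$ commutes with the above $R\mathcal{H}om$. Thus $\theta_\G$ is the composite of $\OO_Z\to\OO_z$ with a generator of $\Hom(\OO_z,(\det\G)^{-1})\simeq\CC$. Finally, the trace induces an isomorphism $\Hom(\OO_z,K_Z)\to\CC$ by Serre duality.
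\end{proof}

A \emph{$\Theta$-stratum} of a stack $\U$ is a union of connected components of its stack of filtrations which maps to $\U$ by a closed immersion. Its \emph{center} consists of the associated graded objects, and carries a canonical action of $\mathbb G_m$. We choose signs so that the virtual normal complex has negative weights.

\begin{theorem}[\textbf{Quantization}; {\cite[Proposition 2.1.3]{HL20}, \cite[Proposition 2.2]{HL16}}]\label{quant}
Let $\U$ be a quasi-compact, quasi-smooth derived algebraic stack over $\CC$ with affine diagonal. Let $\Sigma$ be a $\Theta$-stratum with virtual normal complex $N$, and let $\Lambda$ be a line bundle on $\U$. If $\Lambda\otimes\det N$ has negative weight at every point of the center, then $R\Gamma(\U,\Lambda)\to R\Gamma(\U\setminus\Sigma,\Lambda)$ is an isomorphism.
\end{theorem}

\section{Orthogonal pairs and stability conditions}

Throughout this section $(v,w)$ satisfies the hypotheses of Theorem \ref{main-thm}. In particular, each class of positive rank among $v,w$ has $\Delta>1$. Put
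$$
S=v^\vee,\quad Q=w,\quad T=S+Q,\qquad p=\langle S,S\rangle,\quad q=\langle Q,Q\rangle,\quad m=\omega(S,Q).
$$
The numbers $p$, $q$ and $m=H\cdot c_1(v\cdot w)$ are positive, and $\chi(S,Q)=0$, $\chi(Q,S)=-m$. Our two weights are
\begin{align*}
\delta_Q&=\chi(S,-)+\tfrac12\omega(Q,-)=-\langle S,-\rangle+\tfrac12\omega(T,-),\\
\delta_S&=-\chi(-,Q)+\tfrac12\omega(S,-)=\langle Q,-\rangle+\tfrac12\omega(T,-).
\end{align*}
They satisfy $\delta_Q(Q)=\delta_S(S)=0$ and
$$
\delta_Q(S)=-p-\tfrac m2,\quad \delta_S(Q)=q+\tfrac m2,\quad \delta_Q(\pt)=r(v),\quad\delta_S(\pt)=-r(w).
$$
Exchanging $v$ and $w$ replaces $\delta_Q$ by $\alpha\mapsto-\delta_S(\alpha^\vee)$.

\subsection{Numerical estimates}
Every $\alpha\in K(X)_\RR$ can be written uniquely as $aS+bQ+n$ with $r(n)=d(n)=0$. Then $\omega(\alpha,T)=m(a-b)$, and
$$
\delta_Q(\alpha)=-a(p+\tfrac m2)-\langle S,n\rangle,\qquad\delta_S(\alpha)=b(q+\tfrac m2)+\langle Q,n\rangle.
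$$
Since $\langle S,Q\rangle=m/2$, expanding $\langle\alpha,\alpha\rangle$ gives
\begin{equation}\label{identity}
\langle\alpha,\alpha\rangle=2b\,\delta_S(\alpha)-2a\,\delta_Q(\alpha)-pa^2-qb^2-m(a^2-ab+b^2)+c_1(n)^2.
\end{equation}
By the Hodge index theorem $c_1(n)^2\le0$, with equality only for $n\in\RR\,\pt$. By \eqref{hyp} and Cauchy--Schwarz, $r(\alpha)^2\le pa^2+qb^2$. Hence
\begin{equation}\label{bog}
\Db(\alpha)\le2b\,\delta_S(\alpha)-2a\,\delta_Q(\alpha)-m(a^2-ab+b^2)+c_1(n)^2.
\end{equation}
As $\delta_S$ and $\delta_Q$ do not both vanish on $\pt$, the form $\Db$ is negative definite on $\ker\delta_S\cap\ker\delta_Q$.

\begin{lemma}\label{key-lemma}
The divisor $A=c_1(v\cdot w)+\frac12r(T)^2H$ is ample. Moreover, the inequality
\begin{equation}\label{key}
\tfrac12|\omega(\alpha,T)|\le|\delta_S(\alpha)|+|\delta_Q(\alpha)|
\end{equation}
holds for the class $\alpha$ of any object which is stable for some divisorial stability condition.
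\end{lemma}

\begin{proof}
The cone of curves of $X$ is generated by smooth rational curves $\Gamma$ with $H\cdot\Gamma\le H^2$, namely $(-1)$-curves and rulings. An effective $2$-connected class of positive square is nef. So $A$ is ample if one of the ranks is zero.

Suppose that both ranks are positive, and choose $E,F$ with $H^*(E\otimes F)=0$. The sheaf $E\otimes F$ is semistable of positive slope modulo torsion, so $H^2(E\otimes F(-\Gamma))=0$. Hence $H^1((E\otimes F)|_\Gamma)=0$. Put $e=c_1(v)\cdot\Gamma/r(v)$ and $f=c_1(w)\cdot\Gamma/r(w)$. The sheaves $E|_\Gamma$ and $F|_\Gamma$ have line bundle quotients of degrees at most $\lfloor e\rfloor$ and $\lfloor f\rfloor$. Therefore
\begin{equation}\label{floor}
\lfloor e\rfloor+\lfloor f\rfloor\ge-1.
\end{equation}
Thus $A\cdot\Gamma\ge-r(v)r(w)+\frac12r(T)^2>0$, and $A$ is ample.

If $\Db(\alpha)\ge0$, then \eqref{key} follows from \eqref{bog} and the inequality
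$$a^2-ab+b^2\ge\max(|a|,|b|)\,|a-b|.$$
By Lemma \ref{twist-lemma}(iii), it remains to treat $\alpha=[\OO_\Gamma(j)]$ for a $(-1)$-curve $\Gamma$. Here $|\omega(\alpha,T)|=r(T)$. If $r(w)=0$, then $\delta_S(\alpha)=c_1(w)\cdot\Gamma+r(T)/2$, which suffices. The case $r(v)=0$ is symmetric. Otherwise
$$
\delta_Q(\alpha)=r(v)(e+j+1)+\tfrac12r(w),\qquad\delta_S(\alpha)=r(w)(f-j)+\tfrac12r(v).
$$
By \eqref{floor}, either both $e+j+1$ and $f-j$ are non-negative, or one of them is at least $1$. In each case \eqref{key} holds.
\end{proof}

\begin{lemma}\label{num-lemma}
Let $W\in K(X)_\RR$. Assume that $\delta_S\ge0\ge\delta_Q$ on both $W$ and $T-W$, and that \eqref{key} holds for $W$, $T-W$ and $S-W$. Then $\chi(W,T-W)<0$ unless $W\in\{0,S,T\}$.
\end{lemma}

\begin{proof}
Write $W=xS+yQ+\kappa$ with $\delta_S(\kappa)=\delta_Q(\kappa)=0$. The sign conditions say that $x,y\in[0,1]$. Put $\bar x=1-x$, $\bar y=1-y$ and $k=\frac12\omega(\kappa,T)$. Then $\langle S,\kappa\rangle=-k$ and $\langle Q,\kappa\rangle=k$, so
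$$
\chi(W,T-W)=-x\bar xp-y\bar yq-y\bar xm+k(2\bar x+2y-1)+\langle\kappa,\kappa\rangle.
$$
If $\kappa=0$, the assertion is now clear. Otherwise, \eqref{identity} and $a^2-ab+b^2\ge\frac34(a-b)^2$ give $\langle\kappa,\kappa\rangle<-3k^2/m$. After dividing $p,q,k$ by $m$, it suffices to prove that
$$
\Phi:=-x\bar xp-y\bar yq-y\bar x+k(2\bar x+2y-1)-3k^2\le0.
$$
In this normalization, the three instances of \eqref{key} imply
\begin{equation}\label{three}
k\le xp+yq+y,\qquad k\le\bar xp+\bar yq+\bar x,\qquad -k\le\bar xp+yq.
\end{equation}

Suppose that $k\le0$. Since $1-2\bar x-2y\le\min(x,\bar y)$, the third inequality gives
$$k(2\bar x+2y-1)\le x\bar xp+y\bar yq,$$
and hence $\Phi\le0$.

Suppose that $k>0$. The substitution $(x,y,p,q)\mapsto(\bar y,\bar x,q,p)$ preserves $\Phi$ and exchanges the first two inequalities of \eqref{three}. So we may assume that $y\le\bar x$. If $k\ge y$, the first inequality gives
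$$x\bar xp+y\bar yq\ge\bar x\bar y(xp+yq)\ge\bar x\bar y(k-y).$$
Therefore
$$
\Phi\le k(\bar x+\bar xy+2y-1)-\bar xy^2-3k^2\le3k(y-k)\le0.
$$
If $k<y$, then
$$
\Phi\le-(y-k)(\bar x-k)+k(\bar x+y-1)-2k^2\le-(y-k)^2+k(y-k)-k^2\le0.\qedhere
$$
\end{proof}

\subsection{Comparison with Gieseker stability}
Call a weight $\delta$ with $\delta(u)=0$ \emph{generic} if it lies on no wall for $u$. The stable factors of any object of $\M_\delta(u)$ then have classes proportional to $u$.

\begin{lemma}\label{wall-lemma}
Let $u\in\{v,w\}$, and let $\delta=\delta_{B,\rho}$ be a rational generic weight with $\delta(u)=0$. The objects of $\M_\delta(u)$ which are not Gieseker semistable sheaves form a locus of codimension at least two.
\end{lemma}

\begin{proof}
We may assume that $\M_\delta(u)\ne\emptyset$, so that $H\cdot\ch^B_1(u)>0$. Put $\delta_\tau=\delta+\tau\omega(u,-)$. By \eqref{ray}, Theorem \ref{facts}(3) and Lemma \ref{codim-lemma}, the assertion holds for $\delta_{\tau_0}$ with $\tau_0\gg0$. It then holds for all nearby weights vanishing on $u$, since their semistable objects are $\delta_{\tau_0}$-semistable. Move $\delta$ slightly within its chamber, so that the segment $\{\delta_\tau\}_{0\le\tau\le\tau_0}$ has generic endpoints and meets the walls in finitely many points.

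Let $\tau$ be one of these points, and let $\M_-$ and $\M_+$ be the moduli stacks for slightly smaller and slightly larger parameters. It is enough to show that $\M_-\setminus\M_+$ has codimension at least two in $\M_-$.

A strictly semistable object of $\M_-$ is an extension of objects whose classes $u_1,u_2$ are positive multiples of $u$. In positive rank, $-\chi(u_1,u_2)=r(u_1)r(u_2)(2\Delta(u)-1)>1$. In rank zero the classes $c_1(u_i)$ are nef, hence effective, and so $-\chi(u_1,u_2)\ge2$. By \eqref{count}, we may discard these objects.

Now let $F\in\M_-\setminus\M_+$ be stable. There is an exact sequence $0\to F_1\to F\to F_2\to0$ in $\p(\delta_\tau)$ with $\omega(F_2,F_1)=\omega(u,F_1)\ge1$. Since $\Hom(F,F)=\CC$, the sequence does not split and $\Hom(F_2,F_1)=0$. By Lemma \ref{twist-lemma}(ii), it follows that $\chi(F_2,F_1)\le-1$. Hence
$$\chi(F_1,F_2)=\chi(F_2,F_1)-\omega(F_2,F_1)\le-2,$$
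and \eqref{count} applies again.
\end{proof}

We can now prove Proposition \ref{main-prop}. As for modules, the orthogonal partner serves as a certificate of semistability.

\begin{proof}[Proof of Proposition \ref{main-prop}]
The form $r(w)\delta_Q+r(v)\delta_S$ vanishes on $\pt$, and equals $A\cdot c_1-\beta r$ for some $\beta$. Here $A$ is the ample divisor of Lemma \ref{key-lemma}. The span of $\delta_S$ and $\delta_Q$ also contains a form $\ch_2^B-cr$. After adding a multiple of the first form, we may assume that $A\cdot B=\beta$. The class $e^B(1,0,c)$ then lies in the common kernel and has $\Db=-2c$, so $c>0$. Thus $\delta_S$ and $\delta_Q$ are weights of phases of $\sigma=\sigma_{B,tA}$, where $t^2A^2=2c$.

This construction applies to all nearby pairs of forms, and depends continuously on them. Choose rational forms $\delta_S',\delta_Q'$ close to $\delta_S,\delta_Q$ with
$$
\delta'_S(S)=\delta'_Q(Q)=0,\qquad\delta_Q'(\pt)>0>\delta_S'(\pt),
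$$
and generic for $S$ and $Q$ respectively. They are the weights of phases $\phi_S\in(-1,0)$ and $\phi_Q\in(0,1)$ of a divisorial stability condition $\sigma'$ close to $\sigma$. We show that its slicing $\p$ has the required properties if the perturbation is small enough.

\medskip
\noindent\textbf{Claim:} A general $F\in\M(w)$ lies in $\p(\phi_Q)$.

\begin{proof}[Proof of the Claim]
By Lemma \ref{irr-lemma}, there is $E\in\M(v)$ with $H^*(E\otimes F)=0$.

Assume first that $r(v)>0$. Then $\chi(S,-)=r(v)\delta_{B_0,\rho}$, where
$$B_0=-c_1(v)/r(v)-H/2,\qquad\rho^2=2\Delta(v)-2+H^2/4>0.$$
This is the weight of the phase $1/2$ for $\sigma_{B_0,t_0H}$, where $t_0^2H^2=\rho^2$. The sheaf $F$ lies in the heart of this stability condition. Let $Y\subseteq F$ be its part of phases greater than $1/2$, and let $G=F/Y$.

The object $Y$ is a sheaf whose $\mu_H$-slopes exceed $H\cdot B_0$, so $H^2(E\otimes^LY)=0$. No skyscraper sheaf maps to $G$, so $G$ is a complex of vector bundles in degrees $-1,0$. Hence $\HH^{-1}(E\otimes^LG)$ is torsion-free. It agrees with $E\otimes\HH^{-1}(G)$ outside a finite set, so its slopes are at most $-H^2/2$ and it has no sections. Therefore $H^0(E\otimes^LY)$ injects into $H^0(E\otimes F)=0$. We get $\chi(S,Y)\le0$, which forces $Y=0$. Thus $F$ is semistable for the weight $\chi(S,-)$.

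By Lemma \ref{codim-lemma}, Theorem \ref{facts}(3) and \eqref{ray}, $F$ is stable for $\chi(S,-)+\tau\omega(Q,-)$ when $\tau\gg0$. These weights are affine in $\tau$ and the heart is fixed, so $F$ is stable for $\tau=1/2$. By Lemma \ref{twist-lemma}(i) it is $\sigma$-stable, and hence $\sigma'$-stable.

Assume now that $r(v)=0$. For every saturated subsheaf $Y\subset F$ we have $H^0(E\otimes Y)=0$, so $\chi(S,Y)\le0$. By Lemma \ref{codim-lemma}, $F$ is $\mu_H$-stable. So $\delta_Q(Y)<0$ for $0\ne Y\ne F$, which means that $F$ is $\mu_A$-stable. It is therefore $\sigma$-semistable of phase $0$. Its stable factors are $F^{\vee\vee}$ and shifts $\OO_z[-1]$ of skyscraper sheaves. Since $\Hom(F,\OO_z[-1])=0$, its proper non-zero subobjects of phase $0$ have classes that are negative multiples of $\pt$. As $\delta'_Q(\pt)>0$, it is $\sigma'$-stable.
\end{proof}

The Claim and Lemmas \ref{irr-lemma} and \ref{wall-lemma} prove (i) for $\cQ$. Exchanging $v$ and $w$ and using Theorem \ref{facts}(2) proves it for $\cS$. Since $\cS\neq\emptyset$ and $\delta_Q'(S)<0$, we also get $\phi_Q-\phi_S<1$.

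For (ii), consider the integral classes $\alpha$ with
\begin{equation}\label{finite}
\Db(\alpha)\ge-1,\qquad|\delta_S'(\alpha)|\le|\delta_S'(T)|,\qquad|\delta_Q'(\alpha)|\le|\delta_Q'(T)|.
\end{equation}
Since $\Db$ is negative definite on $\ker\delta_S\cap\ker\delta_Q$, they lie in a finite set that is independent of the small perturbation. So we may assume that, on these classes, every non-zero value of $\delta_S$ or $\delta_Q$ keeps its sign under the perturbation.

The stable factors of $W$ and $U$ have $\delta_S'\ge0\ge\delta_Q'$, and those of $G$ have $\delta_S'<0$ and $\delta_Q'<0$. As $[W]+[U]=T$ and $[G]=S-[W]$, all of these factors satisfy \eqref{finite}. They therefore satisfy the corresponding weak inequalities for $\delta_S$ and $\delta_Q$. We can thus add up \eqref{key} over the factors, and obtain it for $[W]$, $[U]$ and $[G]$. Finally, $[G]\notin\{S,0,-Q\}$, because both $\delta'_S$ and $\delta'_Q$ are negative on $G$. Now Lemma \ref{num-lemma} gives $\chi(W,U)<0$.
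\end{proof}

\section{Proof of Theorem \ref{main-thm}}

Fix a stability condition as in Proposition \ref{main-prop}. We keep the notation $\delta_S',\delta_Q'$ for the weights of $\phi_S,\phi_Q$. Put
$$
\B=\p((\phi_Q-1,\phi_Q]),\qquad\HH=\p([\phi_S,\phi_Q]).
$$
The subcategory $\HH$ is closed under quotients in the heart $\B$. Each $Y\in\B$ has a canonical exact sequence
$$0\to Y_+\to Y\to Y_-\to0,\qquad Y_+\in\HH,\quad Y_-\in\p(<\phi_S).$$
By Lemma \ref{twist-lemma}(ii), the derived stack of objects of $\B$ is quasi-smooth, and $\RHom(Y,F)$ has amplitude $[0,1]$ for all $Y\in\B$ and $F\in\cQ$.

Let $\U$ consist of the objects $Y\in\B$ of class $S$ with the following property:
\begin{equation}\label{cond}
\text{for every quotient $G$ of $Y$ in $\B$, some object of $\HH$ has class $Q+[G]$.}
\end{equation}
Since $[G]=[G_+]+[G_-]$, it suffices to check this for the quotients $G\in\p(<\phi_S)$. These are quotients of $Y_-$. So \eqref{cond} depends only on $Y_-$, and $\cS\subseteq\U$.

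In a bounded family of objects $Y$, the quotients in $\p(<\phi_S)$ have bounded mass, and hence finitely many classes. Properness of Quot spaces then shows that $\U$ is open. Applying \eqref{cond} to $Y_-$ bounds the mass of $Y$, so $\U$ is quasi-compact. We give $\U$ its derived structure.

Let $(G_i)$ be a full exceptional collection on $X$. The universal object over $\cQ$ has a finite filtration with factors $G_i\boxtimes\mathcal E_i$, where each $\mathcal E_i$ is perfect. Taking determinants of the complexes $\RHom(Y,G_i)\otimes\mathcal E_i$ gives
\begin{equation}\label{split}
\det\RHom(Y,F)^{-1}\simeq\Lambda\boxtimes\Theta_v\quad\text{on }\U\times\cQ
\end{equation}
for a line bundle $\Lambda$ on $\U$. We write $\theta(Y,F)$ for the canonical section. For $Y=E^\vee$ it is the theta function of the introduction.

The first lemma says that unstable objects of $\U$ contribute nothing new.

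\begin{lemma}\label{restrict-lemma} The restriction $H^0(\U,\Lambda)\to H^0(\cS,\Lambda)$ is an isomorphism.
\end{lemma}

\begin{proof}
Compare classes $\gamma$ by the lexicographic order of the pairs $(\delta_S'(\gamma),-\delta_Q'(\gamma))$. For a subobject $Y'\subseteq Y$ we have
$$\delta_S'(Y')\le\delta_S'(Y'\cap Y_+)\le\delta_S'(Y_+).$$
Equality holds throughout only if $Y'\subseteq Y_+$ and $Y_+/Y'\in\p(\phi_S)$. Hence $Y_-$ is the unique quotient of $Y$ whose class is minimal in this order.

The class $[Y_-]$ takes finitely many values on $\U$, and it is zero exactly on $\cS$. We remove the loci with non-zero values one at a time, in increasing order. Let $\U'$ be the open substack that remains at some stage, and let $\gamma\ne0$ be a minimal value on it. Let $\Sigma$ be the stack of exact sequences $0\to W\to Y\to G\to0$ in $\B$ with $Y\in\U'$ and $[G]=\gamma$.

By minimality, each such sequence is the canonical one. So $\Sigma\to\U'$ is proper and injective on points. It is unramified because $\Hom(W,G)=0$. It is therefore a closed immersion. Also $W\oplus G\in\U'$, since \eqref{cond} depends only on $G$. Giving $W$ weight $1$ and $G$ weight $0$, we see that $\Sigma$ is a $\Theta$-stratum.

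Its virtual normal complex is $\RHom(W,G)[1]$, which has weight $-1$ and rank $-\chi(W,G)$. By \eqref{split}, $\Lambda$ has weight $\chi(W,Q)$ at $W\oplus G$. The weight in Theorem \ref{quant} is thus
$$\chi(W,Q)+\chi(W,G)=\chi(W,U),$$
where $U\in\HH$ is an object of class $Q+[G]$ given by \eqref{cond}. This is negative by Proposition \ref{main-prop}(ii). So removing $\Sigma$ does not change the cohomology of $\Lambda$.
\end{proof}

The second lemma says that the theta functions of the objects of $\U$, taken in derived families, reproduce every section.

\begin{lemma}\label{repr-lemma}
There exist a proper quasi-smooth derived algebraic space $Z$, a morphism $(Y,F'):Z\to\U\times\cQ$, and an isomorphism $K_Z\simeq Y^*\Lambda\otimes F'^*\Theta_v$ such that
$$
s(F)=\Tr\big(s(F')\,\theta(Y,F)\big)\qquad\text{for all }s\in H^0(\cQ,\Theta_v)\text{ and }F\in\cQ.
$$
\end{lemma}

\begin{proof}
Fix $S_0\in\cS$. For $F_0\in\cQ$, put $V=S_0\oplus F_0\in\HH$. The complex $\mathcal E=\RHom(V,F')$ has amplitude $[0,1]$ on the smooth stack of pairs $(F_0,F')\in\cQ\times\cQ$. Let $\mathcal Z$ be the open part of its derived total space where $V\to F'$ is surjective in $\B$, and let $\pi:\mathcal Z\to\cQ$ record $F_0$.

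Every object of class $Q$ in $\B$ lies in $\p(\phi_Q)$. So the classical truncation of $\mathcal Z$ is the whole relative Quot space of class $Q$. Thus $\pi$ is representable, proper and quasi-smooth.

Let $Y$ be the kernel of $V\to F'$. For $Y'\subseteq Y$, the quotient $V/Y'$ lies in $\HH$ and has class $Q+[Y/Y']$. Hence $Y\in\U$.

The relative dualizing complex of the total space of $\mathcal E$ is the pull-back of $(\det\mathcal E)^{-1}$, shifted by the rank. Indeed, it is an invertible graded $\operatorname{Sym}(\mathcal E^\vee)$-module, so it is induced from its lowest graded piece. That piece is a shifted line bundle on a smooth classical stack, and it is computed by the Koszul complexes of local presentations of $\mathcal E$. The canonical bundle of $\cQ$ is $\det\RHom(F',F')$. Therefore $\pi$ has virtual dimension $\chi(S,Q)=0$, and by \eqref{split} its dualizing line bundle is
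$$
K_\pi\simeq\det\RHom(Y,F')^{-1}\simeq Y^*\Lambda\otimes F'^*\Theta_v.
$$

For $s\in H^0(\cQ,\Theta_v)$, the product $s(F')\theta(Y,F)$ is now a section of $K_\pi\boxtimes\Theta_v$ on $\mathcal Z\times\cQ$. Its trace along $\pi$ is a section $R_s(F_0,F)$ of $\OO\boxtimes\Theta_v$ on $\cQ\times\cQ$. Traces commute with base change, so $R_s$ can be computed on the fibres of $\pi$. The stack $\cQ$ is smooth and irreducible, with a proper good moduli space. Hence $H^0(\cQ,\OO)=\CC$, and \emph{$R_s$ does not depend on $F_0$}.

We may therefore compute $R_s(F)$ by taking $F_0=F$. On the fibre of $\pi$ over $F$, the composite $Y\to V\to F$ is a section of $\RHom(Y,F)$. Its derived zero locus classifies quotients $V\to F'$ together with a factorization of the projection $V\to F$ through $F'$. The resulting map $F'\to F$ is a surjection between objects of the same class, so it is an isomorphism. The zero locus is thus a reduced point. By Lemma \ref{res-lemma},
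$$R_s(F)=c(F)\,s(F),$$
where the scalar $c(F)\ne0$ does not depend on $s$.

If $H^0(\cQ,\Theta_v)=0$, the formula is trivial. Otherwise $R_s/s$ is a non-zero rational function on $\cQ$, independent of $s\ne0$. Multiplication by it preserves the finite-dimensional space $H^0(\cQ,\Theta_v)$, so it is constant. Take $Z$ to be any fibre of $\pi$, and rescale the isomorphism by this constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
Let $\mathcal T\subseteq H^0(\cQ,\Theta_v)$ be the span of the sections $\theta(E^\vee,-)$, where $E\in\M(v)$ and $E^\vee\in\cS$. Let $\ell$ be a linear functional on $H^0(\cQ,\Theta_v)$ that vanishes on $\mathcal T$. Since $\cQ$ is reduced, we can write $\ell(s)=\sum_jc_j\,s(F_j)$ for finitely many points $F_j\in\cQ$, with $c_j$ in the dual of the fibre of $\Theta_v$ at $F_j$. Put
$$
\xi=\sum_jc_j\,\theta(-,F_j)\in H^0(\U,\Lambda).
$$
This section vanishes at the duals of Gieseker semistable sheaves, and these are dense in the smooth stack $\cS$ by Proposition \ref{main-prop}(i). By Lemma \ref{restrict-lemma}, $\xi=0$. Lemma \ref{repr-lemma} now gives
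$$\ell(s)=\Tr\big(s(F')\,\xi(Y)\big)=0$$
for every $s$. Hence $\mathcal T=H^0(\cQ,\Theta_v)$.

Let $s\in H^0(\M(w),\Theta_v)$. By Proposition \ref{main-prop}(i), its restriction to $\M(w)\cap\cQ$ extends to $\cQ$. So $s$ agrees with a linear combination of theta functions on a non-empty open substack of $\M(w)$. By Lemma \ref{irr-lemma}, it does so everywhere. Thus $\SD_{v,w}$ is surjective.

The hypotheses are symmetric in $v$ and $w$, so the transpose is surjective too. The statement about base loci follows from surjectivity and the irreducibility of $\M(v)$.
\end{proof}

\section{Proof of Theorem \ref{counter-thm}}

In this section $X=\PP^1\times\PP^1$.

\begin{proof}[Proof of Theorem \ref{counter-thm}(i)]
Embed $X$ as a quadric in $\PP^3=\PP(\CC^4)$. For $x\in\PP^3$, define $F_x$ by
$$
0\to\OO(-1,-1)\to(\CC^4/x)\otimes\OO\to F_x\to0.
$$
It is torsion-free and globally generated, of rank two, with $c_1=(1,1)$ and $\chi=3$. Let $w$ be its class.

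A torsion-free rank one quotient of $F_x$ is globally generated, and it is not $\OO$. If its slope is at most that of $F_x$, it is $\OO(1,0)$ or $\OO(0,1)$, and then it has $\chi=2>3/2$. So $F_x$ is Gieseker stable. Since $\chi$ is odd and $\chi(w,w)=-2$, the moduli space of class $w$ is a smooth threefold. It is irreducible by Lemma \ref{irr-lemma}. The evaluation map of $F_x$ recovers $x$, so $x\mapsto F_x$ identifies this threefold with $\PP^3$.

Let $v$ be the class of $E=I_Z(0,3)$, where $Z$ has length $6$. Then $\chi(E)=-2$ and $\chi(E(-1,-1))=-6$. Hence $\chi(v\cdot w)=0$ and
$$\Theta_v=\det(\CC^4/x)^{\otimes2}=\OO_{\PP^3}(2).$$

We check that $\theta\ne0$. Let $x\notin X$ and let $Z$ be general. A section of $F_x(0,3)$ is a section $f$ of $(\CC^4/x)\otimes\OO(3)$ on the second factor $\PP^1$. The planes spanned by the fibres of $X$ over this factor give an exact sequence
$$0\to\OO(-1)^2\to(\CC^4/x)\otimes\OO\to\OO(2)\to0.$$
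If our section vanishes on $Z$, then the image of $f$ in $H^0(\OO(5))$ has six zeros, so it is zero. Thus $f$ lies in $H^0(\OO(2))^2=H^0(X,\OO(1,2))$, and the remaining conditions say that this section vanishes on $Z$. The space has dimension $6$, so $f=0$. Hence $(v,w)$ is an orthogonal pair.

Now let $x\in X$. Projection from the line of class $(1,0)$ through $x$ gives a surjection $F_x\to\OO(0,1)$. Its kernel $N$ has rank one and $c_1=(1,0)$, so $H^2(E\otimes N)=0$ for every $Z$. Therefore $H^1(E\otimes F_x)$ surjects onto $H^1(I_Z(0,4))$, which is non-zero because $\chi(I_Z(0,4))=-1$. So every theta function vanishes on the quadric $X$. They span a line in the ten-dimensional space $H^0(\OO_{\PP^3}(2))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter-thm}(ii)]
Put $D=(1,-1)$, fix $z\in X$, and let $w$ be the class of the semistable sheaf $F_0=I_z^{\oplus(r-1)}\oplus\OO(D)$. Then $d(w)=\chi(w)=0$ and $\Delta(w)=1-1/r^2$. So $\epsilon(w)=r^2/(r^2-2)$.

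Every $F\in\M(w)$ is acyclic, and a general one is $\mu_H$-stable by Lemma \ref{codim-lemma}(i). The determinant $\zeta$ of $\RHom(F,\OO)$ is therefore a non-zero section of $\det R\Gamma(F\otimes K_X)$, and $\zeta(F_0)=0$. Let $C$ be a smooth anticanonical curve avoiding $z$, and let $N$ be a general line bundle of degree zero on $C$. Since $F$ is acyclic and $[N]=[\OO_C]$ in $K(X)$, the determinant $\zeta'$ of $R\Gamma(F\otimes N)$ is a section of the same line bundle. It does not vanish at $F_0$. Hence the rational function $\zeta'/\zeta$ is not constant.

A $\mu_H$-stable $F$ is also $\mu_L$-stable for a rational ample class $L$ close to $H$ with $L\cdot D>0$. By the Mehta--Ramanathan theorem, it restricts to a semistable bundle on a smooth curve whose class is a large multiple of $L$. By \cite{Fal93}, there is a semistable bundle $E$ on this curve with $H^*(E\otimes F)=0$. Let $v$ be the class of $E^{\oplus n}$ on $X$. Then $v$ is admissible of rank zero, the pair $(v,w)$ is orthogonal, and
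$$\chi(v)=-c_1(v)\cdot D/r<0.$$
Choose $n$ so large that $-\chi(v)$ exceeds every multiplicity in the divisor of $\zeta$.

If $\zeta(F)=0$, there is a map $F\to\OO$ with cokernel of finite length. For every $E'\in\M(v)$ it induces a surjection $H^1(E'\otimes F)\to H^1(E')$, so $h^1(E'\otimes F)\ge-\chi(v)$. A determinant vanishes to order at least its corank. Hence every theta function is divisible by $\zeta$. If $\SD_{v,w}$ were surjective, multiplication by $\zeta'/\zeta$ would preserve the non-zero finite-dimensional space $H^0(\M(w),\Theta_v)$. This is impossible for a non-constant rational function.
\end{proof}

\begin{remark}
In both examples, $\M(w)$ contains a divisor of strictly $\mu_H$-semistable sheaves which are destabilized by the weight $\chi(v\cdot-)$. Lemma \ref{codim-lemma} rules out such divisors when $\Delta(w)>1$.

Our results do not decide the conjecture for every individual pair with $\epsilon(v)+\epsilon(w)\ge1$, or for classes that are not admissible. They suggest the following problem, which we leave open:
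\begin{itemize}
\item[] \emph{Does strange duality hold for every orthogonal pair if each of the two moduli stacks is defined by Gieseker stability twisted by the other class?}
\end{itemize}
\end{remark}

\begin{thebibliography}{AHLH23}

\bibitem[Abe10]{Abe10} T. Abe, \emph{Deformation of rank 2 quasi-bundles and some strange dualities for rational surfaces}, Duke Math. J. 155 (2010).

\bibitem[AHLH23]{AHLH23} J. Alper, D. Halpern-Leistner, and J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).

\bibitem[AB13]{AB13} D. Arcara and A. Bertram, \emph{Bridgeland-stable moduli spaces for $K$-trivial surfaces}, J. Eur. Math. Soc. 15 (2013).

\bibitem[BLM+21]{BLM21} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry, and P. Stellari, \emph{Stability conditions in families}, Publ. Math. IH\'ES 133 (2021).

\bibitem[Bel08]{Bel08} P. Belkale, \emph{The strange duality conjecture for generic curves}, J. Amer. Math. Soc. 21 (2008).

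\bibitem[BGJ16]{BGJ16} A. Bertram, T. Goller, and D. Johnson, \emph{Le Potier's strange duality, quot schemes, and multiple point formulas for del Pezzo surfaces}, arXiv:1610.04185.

\bibitem[Bri08]{Bri08} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).

\bibitem[CK20]{CK20} C. Chindris and D. Kline, \emph{Edmonds' problem and the membership problem for orbit semigroups of quiver representations}, arXiv preprint, August 2020.

\bibitem[Dan02]{Dan02} G. Danila, \emph{R\'esultats sur la conjecture de dualit\'e \'etrange sur le plan projectif}, Bull. Soc. Math. France 130 (2002).

\bibitem[DSW07]{DSW07} H. Derksen, A. Schofield, and J. Weyman, \emph{On the number of subrepresentations of a general quiver representation}, J. London Math. Soc. 76 (2007).

\bibitem[DW00]{DW00} H. Derksen and J. Weyman, \emph{Semi-invariants of quivers and saturation for Littlewood--Richardson coefficients}, J. Amer. Math. Soc. 13 (2000).

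\bibitem[ES93]{ES93} G. Ellingsrud and S. A. Str{\o}mme, \emph{Towards the Chow ring of the Hilbert scheme of $\PP^2$}, J. Reine Angew. Math. 441 (1993).

\bibitem[Fal93]{Fal93} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).

\bibitem[GR17]{GR17} D. Gaitsgory and N. Rozenblyum, \emph{A study in derived algebraic geometry, I and II}, Amer. Math. Soc., 2017.

\bibitem[GL19]{GL19} T. Goller and Y. Lin, \emph{Rank-one sheaves and stable pairs on surfaces}, arXiv:1907.05180.

\bibitem[GY15]{GY15} L. G\"ottsche and Y. Yuan, \emph{Generating functions for K-theoretic Donaldson invariants and Le Potier's strange duality}, arXiv:1512.06648.

\bibitem[HL16]{HL16} D. Halpern-Leistner, \emph{The equivariant Verlinde formula on the moduli of Higgs bundles}, arXiv:1608.01754.

\bibitem[HL20]{HL20} D. Halpern-Leistner, \emph{Derived $\Theta$-stratifications and the $D$-equivalence conjecture}, arXiv:2010.01127.

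\bibitem[HLS20]{HLS20} D. Halpern-Leistner and S. Sam, \emph{Combinatorial constructions of derived equivalences}, J. Amer. Math. Soc. 33 (2020).

\bibitem[Joh19]{Joh19} D. Johnson, \emph{Representations in strange duality: Hilbert schemes paired with higher rank spaces}, arXiv:1911.10962.

\bibitem[KLS06]{KLS06} D. Kaledin, M. Lehn, and C. Sorger, \emph{Singular symplectic moduli spaces}, Invent. Math. 164 (2006).

\bibitem[KO95]{KO95} S. Kuleshov and D. Orlov, \emph{Exceptional sheaves on del Pezzo surfaces}, Russian Acad. Sci. Izv. Math. 44 (1995).

\bibitem[LP93]{LP93} J. Le Potier, \emph{Syst\`emes coh\'erents et structures de niveau}, Ast\'erisque 214 (1993).

\bibitem[Li25]{Li25} C. Li, \emph{A real reduction of stability conditions}, preprint, 2025.

\bibitem[LZ19]{LZ19} C. Li and X. Zhao, \emph{Smoothness and Poisson structures of Bridgeland moduli spaces on Poisson surfaces}, Math. Z. 291 (2019).

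\bibitem[LQ14]{LQ14} J. Lo and Z. Qin, \emph{Mini-walls for Bridgeland stability conditions on the derived category of sheaves over surfaces}, Asian J. Math. 18 (2014).

\bibitem[Lur18]{Lur18} J. Lurie, \emph{Spectral algebraic geometry}, manuscript, 2018.

\bibitem[MS17]{MS17} E. Macr\`i and B. Schmidt, \emph{Lectures on Bridgeland stability}, in Moduli of curves, Springer, 2017.

\bibitem[MO07]{MO07} A. Marian and D. Oprea, \emph{The level-rank duality for non-abelian theta functions}, Invent. Math. 168 (2007).

\bibitem[Mar17]{Mar17} C. Martinez, \emph{Duality, Bridgeland wall-crossing and flips of secant varieties}, Internat. J. Math. 28 (2017).

\bibitem[PT19]{PT19} D. Piyaratne and Y. Toda, \emph{Moduli of Bridgeland semistable objects on 3-folds and Donaldson--Thomas invariants}, J. Reine Angew. Math. 747 (2019).

\bibitem[STV15]{STV15} T. Sch\"urg, B. To\"en, and G. Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. Reine Angew. Math. 702 (2015).

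\bibitem[Tod08]{Tod08} Y. Toda, \emph{Moduli stacks and invariants of semistable objects on K3 surfaces}, Adv. Math. 217 (2008).

\bibitem[TV07]{TV07} B. To\"en and M. Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).

\bibitem[Yua17]{Yua17} Y. Yuan, \emph{Strange duality on rational surfaces II: higher rank cases}, arXiv:1703.06665.

\bibitem[Yua18]{Yua18} Y. Yuan, \emph{Strange duality on $\PP^2$ via quiver representations}, arXiv:1807.09172.

\end{thebibliography}

\end{document}
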